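# The speed process in a stationary environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Start a multi-type exclusion process on $\mathbb Z$ with each particle labeled by its position. In the TASEP and the ASEP every particle has an asymptotic speed, and the known proofs rest on the special structure of these models. We show that the existence of speeds is an ergodic theorem. Under a moment condition, speeds exist in $L^2$ for every dynamics built from a space-time stationary family of comparisons of labels, whatever their range, direction and dependence. For nearest-neighbor dynamics biased to one side, they exist almost surely. This includes the ASEP with arbitrary bounded stationary random rates $p\ge q$.

The general result comes from a coalescence property: processes started at different times eventually have exactly the same particle trajectories.

We also show that, as the starting time recedes into the past, the rescaled labels converge almost surely to a stationary solution. Its level sets maximize the current. For nearest-neighbor sorting dynamics they give all ergodic stationary configurations, up to ties.

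## 1. Introduction

An exclusion process can be read as a random sorting procedure. Every site of $\mathbb Z$ holds a label, and at random times two sites are compared and their labels are put in a prescribed order. In the multi-type totally asymmetric simple exclusion process (TASEP), each bond $(x,x+1)$ is chosen at rate one and the smaller of its labels is placed at $x+1$. In the asymmetric process (ASEP) this is done at rate $p$, and the opposite order is imposed at rate $q<p$. For each $k$, the sites with labels at most $k$ form an ordinary exclusion process, and the label $k$ moves as a second class particle.

Let $Y_z(t)$ be the label at $z$ at time $t$, starting from $Y_z(0)=z$, and let $X_k(t)$ be the position of label $k$. For the TASEP, Ferrari and Kipnis [11] proved that $X_0(t)/t$ converges in law, and Mountford and Guiol [18] proved that it converges almost surely. Amir, Angel and Valkó [2] studied the joint law of the limits, which they named the *speed process*. They showed that it generates all ergodic stationary measures of the multi-type dynamics, and conjectured that it also exists for the ASEP. That conjecture is now a theorem.

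**Theorem 1.1** (Aggarwal, Corwin and Ghosal [1]). *In the ASEP, $X_0(t)/t$ converges a.s. to a uniform random variable on $[q-p,p-q]$.*

Proofs of such results use either last passage percolation [8, 12, 18] or tail estimates derived from exact formulas [1, 9]. For corner growth with general i.i.d. weights, the analogous statement about the competition interface was proved in [14] under hypotheses on the limit shape.

Convergence in law is better understood [4, 7, 10]. For the step it follows from a hydrodynamic limit, which is available even in a random environment [3]. But convergence in law does not give an individual particle a speed. To our knowledge, the existence of speeds was open already for the TASEP with i.i.d. bond rates.

We show that stationarity is enough, in the following setting.

**Definition 1.2.** A *gate* acts on the labels at two sites $x\neq y$. The *sorting gate* $\sigma_{x,y}$ puts the smaller label at $y$ and the larger at $x$. The *swap gate* $\tau_{x,y}$ exchanges the two labels.

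A *round* is a partition of $\mathbb Z$ into finite intervals, called *blocks*, together with a finite sequence of gates inside each block.

A *stationary network* is a random sequence of rounds $(R_t)_{t\in\mathbb Z}$ whose law is invariant under translations of space and time, and such that the length of the block of $R_0$ containing $0$ has a finite second moment.

A labeling evolves by $Y(t+1)=R_tY(t)$. We write $Y^s(t)$ for the process started from the identity at time $s$, and $X^s_k(t)$ for the position of its label $k$. The superscript is omitted when $s=0$.

No independence, mixing or irreducibility is assumed. Every finite-range exclusion process with bounded stationary random rates is a stationary network. So are multi-lane exclusion and $K$-exclusion. Section 2.1 gives the details.

### 1.1. Main results

**Theorem 1.3** (The speed process). *In every stationary network, and for every $k$, the ratio $X_k(t)/t$ converges in $L^2$ to a random variable $V_k$.*

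We call $(V_k)_{k\in\mathbb Z}$ the *speed process* of the network. When all gates are swaps, Theorem 1.3 is the usual ergodic theorem for the environment seen from a particle. With sorting gates that environment depends on the age of the process and is not stationary.

For almost sure convergence we restrict the gates.

**Definition 1.4.** A stationary network has *independent nearest-neighbor gates* if it is generated as follows. A stationary *environment* specifies the blocks of each round, a finite sequence of bonds $(x,x+1)$ in each block, and for each listed bond the law of a random gate on that bond, possibly absent. Given the environment, these gates are sampled independently.

Let $a$ be the probability that such a gate exchanges an increasing pair of labels, and $b$ the probability that it exchanges a decreasing pair. The network is *biased* if $b\le\min(a,1/2)$ for every listed bond.

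The numbers $a,b$ may vary from gate to gate. The case $(a,b)=(1,0)$ is the TASEP with an arbitrary stationary process of jump times, subject only to the block condition.

**Theorem 1.5.** *In a biased network, $X_k(t)/t\to V_k$ almost surely.*

Theorem 1.3 rests on the following fact, which holds for all networks. Write $V^s_k$ for the speed of label $k$ in $Y^s$.

**Theorem 1.6** (Coalescence). *In every stationary network, a.s. for all $s<s'$ there is a permutation $\kappa_{s,s'}$ of $\mathbb Z$ such that, for each $k$,*
$$X^s_k(t)=X^{s'}_{\kappa_{s,s'}(k)}(t)\qquad\text{for all large } t .$$
*Moreover $V^{s'}_{\kappa_{s,s'}(k)}=V^s_k$, and $\kappa_{0,m}(k)/m\to V_k$ a.s. as $m\to\infty$.*

Thus changing the starting time only renames the eventual trajectories. The speed process is carried by a stationary flow of permutations, in which each entry travels at its own speed. For the TASEP this flow is implicit in the coupling proof of stationarity in [2, Section 4.1].

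### 1.2. Results: Stationary solutions

One may also fix the time of observation and move the starting time. Let
$$D_n(z,t)=z-Y^{t-n}_z(t).$$
This is the displacement of the particle found at $(z,t)$ when the process is started $n$ rounds earlier.

An *equilibrium* is a random labeling $Z(z,t)$, jointly stationary with the network, such that $Z(\cdot,t+1)=R_tZ(\cdot,t)$ for all $t$. A random set $A\subset\mathbb Z^2$ is an *equilibrium set* if $-\mathbf 1_A$ is an equilibrium. Its sections $A_t$ are then the particle configurations of a stationary one-type process.

We abbreviate $\mathbb P(A)=\mathbb P(0\in A_0)$ and $\mathbb E[F;A]=\mathbb E[F(0,0);\,0\in A_0]$. With $I$ the block of $R_0$ containing $0$, the *current* of $A$ is
$$j(A)=\mathbb E\Big[\frac1{|I|}\Big(\sum_{z\in I\cap A_1}z-\sum_{z\in I\cap A_0}z\Big)\Big].$$

**Theorem 1.7** (Backward speeds). *In every stationary network, $D_n(z,t)/n$ converges a.s. and in $L^2$ to a limit $U(z,t)$, which has the law of $V_0$. The labeling $-U$ is an equilibrium. For every equilibrium set $A$ and every $u\in\mathbb R$,*
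$$j(A)-u\,\mathbb P(A)\le \mathbb E(U-u)^+ .$$
*Equality holds for $A=\{U>u\}$, and it forces $\{U>u\}\subset A\subset\{U\ge u\}$ a.s.*

So the law of the speed is determined by the concave envelope of the relation between density and current. We also obtain local equilibrium in the rarefaction fan, with no averaging in space or time.

**Corollary 1.8.** *If $\mathbb P(U=u)=0$ and $x_t/t\to u$ with $x_t\in\mathbb Z$, then $\{z: Y_{x_t+z}(t)\le0\}$ converges in law to $\{z:U(z,0)>u\}$.*

We call an equilibrium *ergodic* if, jointly with the network, it is ergodic for the group of space-time translations.

**Theorem 1.9.** *Suppose that all gates are sorting gates between neighboring sites, in either direction. For every ergodic equilibrium set $A$ there is $u\in[-\infty,\infty]$ such that*
$$\{U>u\}\subset A\subset\{U\ge u\}\qquad\text{a.s.}$$
*If the law of $U$ has no atoms, every ergodic equilibrium is a.s. a nonincreasing function of $U$.*

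This is a pathwise form of [2, Corollary 1.6], valid in any environment.

### 1.3. The ASEP

Let $p_x(t)\ge q_x(t)\ge0$ be bounded measurable random rates, jointly stationary under integer translations of $x$ and $t$. Given the rates, apply $\sigma_{x,x+1}$ at rate $p_x(t)$ and $\sigma_{x+1,x}$ at rate $q_x(t)$. The rates may be constant in time.

**Corollary 1.10.** *For almost every realization of the rates, a.s. $X_k(t)/t$ converges for every $k$ as $t\to\infty$ through real times.*

For constant rates the limit is uniform by [10, Theorem 2.1]. This gives a proof of Theorem 1.1 that uses no exact formulas.

When the asymmetry is the same everywhere, the forward and backward speeds have the same joint law up to sign and time reversal.

**Corollary 1.11.** *Consider a network with independent nearest-neighbor gates such that $b=\lambda a$ for a fixed $\lambda\in[0,1]$. Let $U^*$ be the backward speeds for the time-reversed environment. Given the environment, $(V_k)_k$ has the law of $(-U^*(k,0))_k$. In particular the speed process, read as a labeling, has the law of an equilibrium for the reversed environment.*

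This extends the stationarity theorems [2, Theorems 1.5 and 1.11].

*Remarks.* Two questions are left open. We do not know whether the convergence in Theorem 1.3 is almost sure for every network. We also prove nothing about convoys, the infinite sets of particles with a common speed found in [2].

### 1.4. Overview of the paper

Section 2 expresses a round as a nonexpansive map on $L^2$. This is a microscopic counterpart of Brenier's $L^2$ formulation of conservation laws [6].

Section 3 proves Theorem 1.7. As abstract statements about such a map, the mean convergence is due to Pazy [19] and the almost sure convergence belongs to the nonlinear ergodic theory of Lin and Wittmann [17, 20]. We give complete proofs, following Kohlberg and Neyman [15] and Garsia [13], because we need the intermediate estimates.

Those theorems concern a fixed site, and do not follow a particle. The passage to particles is made in Sections 4 and 5. In Section 4 we note that the labels are distinct integers, so every gate that treats two processes differently uses up a definite amount of their $L^2$ distance. This proves Theorems 1.3 and 1.6.

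Section 5 proves Theorem 1.5. As in [1, 9], we add particles behind the second class particle, and the comparison is a label coupling in the style of Balázs and Seppäläinen [5]. A single ergodic estimate takes the place of the tail bounds that [1, 9] need on every scale.

Section 6 proves Theorem 1.9 and Corollary 1.11.

## 2. Preliminaries

### 2.1. Construction of the process

Suppose that gates of bounded range occur at Poisson times, with bounded stationary random rates. Let $R_t$ consist of the gates in the time interval $(t,t+1]$. Cut $\mathbb Z$ at every bond that none of these gates straddles. By comparison with constant rates, the block lengths have exponential tails, so this is a stationary network.

A periodic model becomes stationary after a uniform random shift. Multi-lane exclusion is of this kind. For $K$-exclusion, represent a site by $K$ consecutive slots. A jump sorts the slots at each of the two sites, and then compares the smallest label at the departure site with the largest at the arrival site.

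For the ASEP of Section 1.3, put the Poisson times of rate $p+q$ into the environment. Then $a=p/(p+q)$ and $b=q/(p+q)$, so the network is biased.

The reflection $(Y_z)\mapsto(-Y_{-z})$ fixes the identity labeling. It maps stationary networks to stationary networks and biased networks to biased networks. It replaces $X_0$ by $-X_0$, and $D_n(z,t)$ by $-D_n(-z,t)$.

We allow labels in $[-\infty,\infty]$. Two labelings $Y,Y'$ *disagree* at a sorting gate $\sigma_{x,y}$ if, just before it acts, $(Y_x-Y_y)(Y'_x-Y'_y)<0$.

**Lemma 2.1.** *A round permutes the labels within each block. It is monotone and continuous in the labels, and commutes with nondecreasing maps of the labels.*

*For finite labelings $Y,Y'$ and a block $I$, a gate of $I$ at which they disagree increases $\sum_IY_zY'_z$ by $|Y_x-Y_y|\,|Y'_x-Y'_y|$. It decreases $\sum_I(Y_z-Y'_z)^2$ by twice this amount. All other gates leave both sums unchanged.*

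*Proof.* The first claims hold for a single gate, whose outputs are inputs or their maximum and minimum. At a disagreement exactly one of the two labelings is transposed, which gives the stated change in $\sum Y_zY'_z$. At any other gate the two labelings can be taken to undergo the same permutation. Finally, $\sum Y_z^2$ and $\sum Y_z'^2$ never change. ∎

### 2.2. Displacements

We realize the network, and any equilibrium under discussion, on a probability space where the translations $\theta_{z,t}$ act and preserve the measure. A *field* is an array of the form $F(z,t)=F(0,0)\circ\theta_{z,t}$. Expectations, inner products and the $L^2$ norm $\|\cdot\|$ of fields refer to their values at $(0,0)$. Let $B(z,t)$ be the length of the block of $R_t$ containing $z$.

We use two standard forms of the mass transport principle. Let $f$ be a random function on $\mathbb Z$, $\pi$ a random permutation, and $I$ the part containing $0$ of a random partition into finite intervals, all jointly invariant in law under translations. Then
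$$f(\pi(0))\overset d=f(0),\qquad \mathbb Ef(0)=\mathbb E\Big[\frac1{|I|}\sum_{z\in I}f(z)\Big]. \tag{2.1}$$
The second identity requires $f$ to be nonnegative or integrable.

In particular, if $\pi$ preserves the blocks of $R_0$ and maps $A_0$ onto $A_1$, then
$$\mathbb E[\pi(0);\,0\in A_0]=j(A),\qquad \mathbb E[\pi(0);\,0\notin A_0]=-j(A). \tag{2.2}$$

For a field $F$, define a field $\Phi F$ by
$$(\Phi F)(z,t+1)=z-(R_tY)_z,\qquad\text{where } Y_x=x-F(x,t).$$
Thus $D_n=\Phi^n0$. If $\pi$ is the permutation of sites that $R_t$ performs on this labeling, then
$$(\Phi F)(\pi(x),t+1)=F(x,t)+\pi(x)-x,\qquad |\pi(x)-x|\le B(x,t). \tag{2.3}$$
Here a sorting gate leaves equal labels in place. By (2.1) and (2.3), $\Phi$ maps $L^2$ to itself.

**Lemma 2.2.** *Let $F,G\in L^2$ be fields, $c\in\mathbb R$, and $A$ an equilibrium set.*

1. *$\Phi$ is monotone, $\Phi(F+c)=\Phi F+c$, and $\mathbb E\,\Phi F=\mathbb EF$.*
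2. *$\|\Phi F-\Phi G\|\le\|F-G\|$ and $\mathbb E(\Phi F-\Phi G)^+\le\mathbb E(F-G)^+$.*
3. *$\mathbb E[\Phi F;A]\ge\mathbb E[F;A]+j(A)$.*

*Proof.* Part 1 and the first inequality of part 2 follow from Lemma 2.1, by averaging over blocks with (2.1). Next, $(\Phi F-\Phi G)^+\le\Phi(F\vee G)-\Phi G$, and the right side has mean $\mathbb E(F-G)^+$.

For part 3, apply Lemma 2.1 to $Y_x=x-F(x,0)$ and $Y'=-\mathbf 1_{A_0}$. This gives
$$\sum_{z\in I\cap A_1}\big((\Phi F)(z,1)-z\big)\ge\sum_{z\in I\cap A_0}\big(F(z,0)-z\big).$$
Divide by $|I|$ and take expectations. ∎

## 3. Backward speeds

### 3.1. Mean convergence

**Lemma 3.1.** *There are a field $U\in L^2$ and numbers $\varepsilon_m\to0$ such that, for all $n\ge0$ and $m\ge1$,*
$$\Big\|\frac{D_{n+m}-D_n}m-U\Big\|\le\varepsilon_m. \tag{3.1}$$
*In particular $D_m/m\to U$ in $L^2$.*

*Proof.* By Lemma 2.2, $\|D_{n+m}-D_n\|\le\|D_m\|$. So $\|D_n\|$ is subadditive, and $\alpha=\lim\|D_n\|/n$ exists. Let $U$ be a weak limit point of $2N^{-2}\sum_{n=1}^ND_n$. Then $\|U\|\le\alpha$.

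Fix $F\in L^2$ and sum the inequalities $\|D_{n+1}-\Phi F\|^2\le\|D_n-F\|^2$ over $0\le n<N$. We get
$$\|D_N\|^2\le2\Big\langle\sum_{n=1}^ND_n,\Phi F\Big\rangle-2\Big\langle\sum_{n=0}^{N-1}D_n,F\Big\rangle+N\big(\|F\|^2-\|\Phi F\|^2\big).$$
Dividing by $N^2$ and passing to the limit gives $\langle U,\Phi F-F\rangle\ge\alpha^2$.

Taking $F=D_n,\dots,D_{n+m-1}$ yields $\langle U,D_{n+m}-D_n\rangle\ge m\alpha^2$. The square of the left side of (3.1) is therefore at most $\|D_m/m\|^2-\alpha^2$, which tends to $0$. ∎

The uniformity in $n$ will be essential in Section 4. Part 3 of Lemma 2.2 gives $\mathbb E[D_n;A]\ge nj(A)$, and so
$$j(A)\le\mathbb E[U;A]\qquad\text{for every equilibrium set }A. \tag{3.2}$$

### 3.2. Almost sure convergence

Fix $c\in\mathbb R$ and define
$$\Psi F=(\Phi F-c)^+,\qquad W_n=\Psi^n0 .$$
The map $\Psi$ is monotone and $W_1\ge W_0$, so $W_n$ increases to a field $W$ with values in $[0,\infty]$. By induction,
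$$W_n\ge(D_n-cn)^+. \tag{3.3}$$
By continuity, $W=(\Phi W-c)^+$. The set $A^{(c)}=\{W=\infty\}$ is where the label $z-W$ equals $-\infty$, so it is an equilibrium set.

**Lemma 3.2.** *Almost surely $\{U>c\}\subset A^{(c)}\subset\{U\ge c\}$, and $j(A^{(c)})=\mathbb E[U;A^{(c)}]$. Moreover,*
$$\mathbb E[W_{n+1}-W_n]\ge\mathbb E(U-c)^+\quad\text{for all }n,\qquad W_n/n\to(U-c)^+\ \text{ in }L^1. \tag{3.4}$$

*Proof.* Write $A=A^{(c)}$ and $r_n=(c-\Phi W_n)^+$, so that $W_{n+1}=\Phi W_n-c+r_n$. Since $W_n\ge0$, (2.3) gives $r_n(z,t+1)\le|c|+B(z,t)$. The fields $r_n$ decrease to $r=(c-\Phi W)^+$, which vanishes on $A$. Hence
$$\mathbb E[W_{n+1}-W_n]=\mathbb Er_n-c\ \downarrow\ \gamma:=\mathbb Er-c.$$

To compute $\gamma$, let $\pi$ be the permutation that $R_0$ performs on the labels $z-W(z,0)$. It maps $A_0$ onto $A_1$. Let $H$ equal $W$ off $A$ and $0$ on $A$. By (2.3),
$$H(\pi(0),1)-H(0,0)=\big(\pi(0)-c+r(\pi(0),1)\big)\mathbf 1\{0\notin A_0\}.$$
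The two terms on the left are finite and, by (2.1), have the same law. Their difference is integrable, so it has mean zero: truncate both terms at $N$ and use dominated convergence. By (2.1) and (2.2), this says $\mathbb Er=j(A)+c\,(1-\mathbb P(A))$. Thus $\gamma=j(A)-c\,\mathbb P(A)$.

Since $\gamma=\lim\mathbb EW_n/n$, inequalities (3.3) and (3.2) give
$$\mathbb E(U-c)^+\le\gamma=j(A)-c\,\mathbb P(A)\le\mathbb E[U-c;A]\le\mathbb E(U-c)^+.$$
So equality holds throughout. This proves the inclusions, the formula for $j(A)$, and the first part of (3.4). Finally, $W_n/n-(D_n/n-c)^+$ is nonnegative and its mean tends to $0$, which proves the second part. ∎

*Proof of Theorem 1.7.* On $\{U<c\}$ we have $W<\infty$, and $D_n\le cn+W$ by (3.3). Using all rational $c$, we get $\limsup D_n/n\le U$ a.s. Reflection gives $\liminf D_n/n\ge U$ a.s.

By (2.1), $X_0(t)=D_t(X_0(t),t)$ has the law of $D_t(0,0)$. So $U$ has the law of $V_0$, whose existence is proved in Section 4 using only Lemma 3.1.

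We have $Y^s_z(t)/|s|\to-U(z,t)$ as $s\to-\infty$. A round is continuous and commutes with multiplication by positive constants. Hence $-U$ is an equilibrium, and each $\{U>u\}$ is an equilibrium set.

By (3.2), $j(A)-u\,\mathbb P(A)\le\mathbb E[U-u;A]\le\mathbb E(U-u)^+$, and equality forces the stated inclusions. If $c$ is not an atom of $U$, then $A^{(c)}=\{U>c\}$ a.s. Let $c\downarrow u$ through such values. Lemma 3.2 and dominated convergence give
$$j(\{U>u\})=\mathbb E[U;U>u], \tag{3.5}$$
which is the case of equality. ∎

*Proof of Corollary 1.8.* By stationarity, the set in question has the law of $\{z:D_t(z,0)\ge z+x_t\}$. At each $z$, its indicator converges a.s. to that of $\{U(z,0)>u\}$. ∎

## 4. Coalescence

Fix $m\ge1$ and compare $Y=Y^0$ with $Y'=Y^m$. For $t\ge m$,
$$Y'_z(t)-Y_z(t)=(D_t-D_{t-m})(z,t). \tag{4.1}$$

**Lemma 4.1.** *The expected total number of disagreements between $Y$ and $Y'$ in which a given label of $Y$ takes part is at most $\|D_m\|^2$. The same holds for a given label of $Y'$.*

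*Proof.* Let $N(z,t)$ be the number of disagreements during $R_t$ that involve the label $Y_z(t)$. The labels of each process are distinct integers. So by Lemma 2.1, each disagreement in a block $I$ lowers $\sum_I(Y'_z-Y_z)^2$ by at least $2$. It also contributes exactly $2$ to $\sum_IN(z,t)$. Averaging over blocks and using (4.1),
$$\mathbb EN(0,t)\le\|D_t-D_{t-m}\|^2-\|D_{t+1}-D_{t+1-m}\|^2 .$$
The sum of the right side over $t\ge m$ is at most $\|D_m\|^2$.

The map $k\mapsto X_k(t)$ is a permutation, so $\mathbb EN(X_0(t),t)=\mathbb EN(0,t)$ by (2.1). This proves the claim for label $0$ of $Y$. Translation gives the other labels, and the proof for $Y'$ is identical. ∎

*Proof of Theorems 1.3 and 1.6.* At a gate that is not a disagreement, $Y$ and $Y'$ undergo the same permutation of sites. So after its last disagreement, a label $k$ of $Y$ shares its site forever with one label of $Y'$, which we call $\kappa_{0,m}(k)$. The same is true with the two processes interchanged, so $\kappa_{0,m}$ is a permutation.

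Translating in time defines $\kappa_{s,s'}$ for all $s<s'$. These permutations satisfy $\kappa_{s,s''}=\kappa_{s',s''}\circ\kappa_{s,s'}$.

Let $\delta_t=Y^m_{X_0(t)}(t)$. Then a.s. $\delta_t=\kappa_{0,m}(0)$ for all large $t$. By (4.1),
$$\delta_t=(D_t-D_{t-m})(X_0(t),t),\qquad X_0(t)=D_t(X_0(t),t).$$
Hence (2.1) and (3.1) give
$$\Big\|\frac{\delta_t}m-\frac{X_0(t)}t\Big\|=\Big\|\frac{D_t-D_{t-m}}m-\frac{D_t}t\Big\|\le\varepsilon_m+\varepsilon_t. \tag{4.2}$$
Since $\mathbb P(\delta_t\ne\delta_{t'})\to0$ as $t,t'\to\infty$, Chebyshev's inequality shows that for every $\epsilon>0$,
$$\limsup_{t,t'\to\infty}\ \mathbb P\Big(\Big|\frac{X_0(t)}t-\frac{X_0(t')}{t'}\Big|>2\epsilon\Big)\le\frac{2\varepsilon_m^2}{\epsilon^2}.$$
The left side does not depend on $m$, so it is zero. Thus $X_0(t)/t$ converges in probability to a limit $V_0$. It has the law of $D_t/t$, so its squares are uniformly integrable and the convergence holds in $L^2$. This proves Theorem 1.3.

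Trajectories that eventually coincide have the same speed, so $V^{s'}_{\kappa_{s,s'}(k)}=V^s_k$. Fatou's lemma applied to (4.2) gives
$$\|\kappa_{0,m}(0)/m-V_0\|\le\varepsilon_m .$$
By (2.1), the map $T\omega=\theta_{\kappa_{0,1}(0),\,1}\,\omega$ preserves $\mathbb P$. The composition rule gives $\kappa_{0,m}(0)=\sum_{i<m}\kappa_{0,1}(0)\circ T^i$, and the summands are in $L^2$. By Birkhoff's theorem $\kappa_{0,m}(0)/m$ converges a.s., and the limit must be $V_0$. ∎

## 5. Almost sure speeds

### 5.1. A moving wall

Fix $c$, and let $\Psi$ and $W_n$ be as in Section 3.2. For an integer $K\ge0$, let $W^K_t=\Psi^tK$ be the iterates of the constant field $K$, and put
$$\xi^K(t)=\{z:\ z-ct\le W^K_t(z,t)\}.$$
The labeling $G_z(t)=z-ct-W^K_t(z,t)$ satisfies
$$G_z(0)=z-K,\qquad G_z(t+1)=\min\big((R_tG(t))_z,\ z-c(t+1)\big).$$
Therefore $\xi^K$ is the one-type process started from $(-\infty,K]$, with one modification: at each integer time $t\ge1$, all sites $z\le ct$ are filled.

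The sets $\xi^K\subset\xi^{K+1}$ differ at one site, initially $K+1$. This discrepancy is a second class particle in the modified process. It is killed at the first integer time $t\ge1$ at which it lies in $(-\infty,ct]$. Let $E_K(t)$ be the event that it is alive at time $t$, and let $E_K=\bigcap_tE_K(t)$.

**Lemma 5.1.** *In every stationary network, $\sup_K\mathbb P(E_K)\ge\mathbb P(U>c)$.*

*Proof.* Let $L\ge1$ be an integer. By stationarity,
$$\sum_{K=0}^{L-1}\mathbb P(E_K(t))=\mathbb E|\xi^L(t)\setminus\xi^0(t)|=\sum_{z\in\mathbb Z}\mathbb P\big(W_t(0,0)<z-ct\le W^L_t(0,0)\big).$$
The right side is at least $\mathbb E[W^L_t-W_t]-1$.

Lemma 2.2 implies $\mathbb E(\Psi F-\Psi F')^+\le\mathbb E(F-F')^+$. Since $W_{t+m}=\Psi^tW_m$, it follows that $\mathbb E[W_{t+m}-W^L_t]\le\mathbb E(W_m-L)^+$. Combining this with the first part of (3.4),
$$\mathbb E[W^L_t-W_t]\ge m\,\mathbb E(U-c)^+-\mathbb E(W_m-L)^+ .$$
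This bound does not depend on $t$. Letting $t\to\infty$,
$$L\,\sup_K\mathbb P(E_K)\ge m\,\mathbb E(U-c)^+-\mathbb E(W_m-L)^+-1 .$$
Take $L=\lceil\epsilon m\rceil$ and let $m\to\infty$. The second part of (3.4) gives
$$\sup_K\mathbb P(E_K)\ge\frac{\mathbb E(U-c)^+-\mathbb E(U-c-\epsilon)^+}{\epsilon}\ge\mathbb P(U>c+\epsilon).$$
Now let $\epsilon\downarrow0$. ∎

### 5.2. Removing the wall

The wall only adds particles. In a biased network, this can only hold a second class particle back.

**Lemma 5.2.** *In a biased network, $\mathbb P\big(X_{K+1}(t)>ct\text{ for all }t\ge1\big)\ge\mathbb P(E_K)$.*

*Proof.* Let $\eta^K(t)=\{z:Y_z(t)\le K\}$. Both $\eta^{K+1}$ and $\xi^K$ lie between $\eta^K$ and $\xi^{K+1}$.

Condition on the environment, and run the pair $(\eta^K,\xi^{K+1})$ one gate at a time in each block. Put $S=\xi^{K+1}\setminus\eta^K$. Call a gate *internal* if both of its sites belong to $S$ when it acts. An internal gate has no effect on the pair.

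We construct two walkers $P$ and $Q$ on $S$, both starting at $K+1$. At a gate that is not internal, a walker on one of its sites follows the element of $S$ there. At an internal gate on $(x,x+1)$ we use fresh randomness, with these probabilities:

| | from $x$ to $x+1$ | from $x+1$ to $x$ |
|---|---|---|
| $P$ | $a$ | $b$ |
| $Q$ | $b$ | $a$ |

The walker $Q$ is killed at the first integer time $t\ge1$ with $Q\le ct$.

In the pair $(\eta^K,\eta^{K+1})$, the other sites of $S$ are holes. So the first row of the table gives the transitions of the second class particle at internal gates, and $P$ has the law of $X_{K+1}$. In the pair $(\xi^K,\xi^{K+1})$, the other sites of $S$ are first class particles. So the second row gives the transitions of its discrepancy, and $Q$ survives forever with probability $\mathbb P(E_K)$.

We couple the walkers so that $Q\le P$ as long as $Q$ is alive. Gates join neighboring sites, so the order is at risk only at an internal gate containing both walkers. There are three cases.

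- Both are at $x$. Since $b\le a$, we can let $Q$ move only if $P$ moves.
- Both are at $x+1$. Since $b\le a$, we can let $P$ move only if $Q$ moves.
- $Q=x$ and $P=x+1$. Each moves with probability $b\le1/2$, so we can make the two moves mutually exclusive.

In each case the order is kept. If $Q$ survives forever, then $P(t)\ge Q(t)>ct$ for all $t\ge1$. ∎

*Proof of Theorem 1.5.* Let $\underline V=\liminf X_0(t)/t$. By Lemmas 5.1 and 5.2 and translation invariance,
$$\mathbb P(\underline V\ge c)\ge\mathbb P(U>c)=\mathbb P(V_0>c)\qquad\text{for every }c .$$
Theorem 1.3 gives $\underline V\le V_0$ a.s. Hence $\{\underline V\ge c\}=\{V_0\ge c\}$ a.s. whenever $c$ is not an atom of $V_0$, and so $\underline V=V_0$ a.s. Applying this to the reflected network gives $\limsup X_0(t)/t=V_0$ a.s. ∎

*Proof of Corollary 1.10.* The network is biased, so Theorem 1.5 applies along integer times. During $[t,t+1]$, label $k$ moves by at most $B(X_k(t),t)$. By (2.1) this has the law of $B(0,0)$, so it is a.s. $o(t)$ by the Borel–Cantelli lemma. Fubini's theorem gives the statement for almost every realization of the rates. ∎

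## 6. Stationarity

The next proof adapts Liggett's discrepancy argument [16]. The usual irreducibility assumption is replaced by a comparison of currents.

*Proof of Theorem 1.9.* Fix $u\in\mathbb R$ and let $C=\{U>u\}$. Call the sites of $C\setminus A$ *positive* discrepancies and those of $A\setminus C$ *negative* discrepancies. We claim that at least one of the two kinds has probability zero.

A sorting gate that meets one discrepancy of each kind destroys both, and no gate creates a discrepancy. Their density is constant in time, so by (2.1) there is a.s. no such gate. At every gate, therefore, one of $A$ and $C$ contains the other on the two sites involved.

It follows that $A\cap C$ and $A\cup C$ are equilibrium sets. Since gates join neighbors, we can also follow the discrepancies through time so that they keep both their order and their signs.

Let $\pi$ be the resulting map from discrepancies at time $0$ to those at time $1$. Extend it to each block of $R_0$ by matching the remaining sites in order. By (2.1), the map $\omega\mapsto\theta_{\pi(0),1}\omega$ preserves $\mathbb P$. It also preserves the events that the origin is positive and that it is negative. By Birkhoff's theorem, the discrepancy starting at $z$ has an asymptotic speed $w_z$. Using (2.1) and the definition of the current,
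$$\mathbb E[w_0;C\setminus A]=j(C)-j(A\cap C),\qquad \mathbb E[w_0;A\setminus C]=j(A\cup C)-j(C).$$

The speeds $w_z$ are nondecreasing in $z$, because the order is kept. They cannot cross any rational level, since the crossing would select one site of $\mathbb Z$ in a translation invariant way. So all discrepancies have the same speed. This speed is invariant under space-time translations, and by ergodicity it is a constant $w$.

Now (3.2) and (3.5) give
$$w\,\mathbb P(C\setminus A)\ge\mathbb E[U;C\setminus A],\qquad w\,\mathbb P(A\setminus C)\le\mathbb E[U;A\setminus C].$$
If both probabilities were positive, the first inequality would give $w>u$ and the second $w\le u$. This proves the claim.

Thus for each $u$, either $\{U>u\}\subset A$ a.s. or $A\subset\{U>u\}$ a.s. Let $u_0$ be the infimum of those $u$ for which the first alternative holds. Then $\{U>u_0\}\subset A\subset\{U\ge u_0\}$ a.s.

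Finally, suppose that $U$ has no atoms and let $Z$ be an ergodic equilibrium. For rational $y$, the set $\{Z\le y\}$ is an ergodic equilibrium set, so it equals $\{U>u(y)\}$ a.s. for some constant $u(y)$. Hence $Z=\inf\{y\in\mathbb Q:U>u(y)\}$ a.s., which is a nonincreasing function of $U$. ∎

*Proof of Corollary 1.11.* Let $T_x$ be the random operation that exchanges the labels at $x,x+1$ if they are increasing, and exchanges them with probability $\lambda$ otherwise. We use the symmetry of [2, Lemma 3.1]. It states that if $T_{x_1},\dots,T_{x_n}$ are applied in this order to the identity, then the inverse of the resulting permutation has the law obtained by applying them in the opposite order.

A gate with parameters $(a,\lambda a)$ acts on a single labeling as $T_x$ with probability $a$, and as the identity otherwise. Condition on these choices. Over $n$ rounds, the positions of finitely many labels depend on only finitely many gates, and so do the labels at finitely many sites. We may therefore apply the symmetry to the gates inside $[-N,N]$ and let $N\to\infty$.

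In the reversed environment, round $t$ has the blocks of round $-t-1$, with the bonds listed in the opposite order. Let $D^*_n$ be its displacement fields. We have shown that, given the environment,
$$\big(X_k(n)-k\big)_{k\in\mathbb Z}\overset d=\big(-D^*_n(k,0)\big)_{k\in\mathbb Z}.$$
Divide by $n$, and apply Theorem 1.3 on the left and Theorem 1.7 on the right. ∎
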